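\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PA}{\mathsf{PA}}
\newcommand{\BA}{\mathsf{BA}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Bis}{\operatorname{Bis}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sec}{\operatorname{Sec}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
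\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\renewcommand{\themthm}{\Alph{mthm}}
\numberwithin{equation}{section}

\title[Classifying groupoid models of Kirchberg algebras]{Groupoid models of Kirchberg algebras are classified up to refinement by $K$-local spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the principal ample groupoid models of unital Kirchberg algebras up to common refinement. Two models embed into a third, by embeddings that are isomorphisms on $K$-theory, if and only if their algebraic $K$-theory spectra have equivalent pointed $K$-localisations. We determine the range of this invariant and realise every map between invariants by a morphism of groupoids into a refinement. In particular, every unital UCT Kirchberg algebra has a C$^*$-diagonal with Cantor spectrum.
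\end{abstract}

\maketitle

\section*{Introduction}

The Kirchberg--Phillips theorem classifies the Kirchberg algebras satisfying the universal coefficient theorem (UCT) by their $K$-theory (\cite{Kir,Phi}). Evington and Sibbel recently showed that each of these algebras comes from a principal \'etale groupoid (\cite{ES-all}; see also \cite{PGM}). With the work of Xin Li in the stably finite case (\cite{Li20}), this gives a C$^*$-diagonal, in the sense of \cite{Kum86,Ren}, in every classifiable C$^*$-algebra. The reason given in \cite{ES-all} for insisting on principal groupoids is the hope that diagonals can themselves be classified by $K$-theoretic invariants. This paper proves such a classification theorem.

The $K$-theory of the algebra cannot determine a diagonal up to conjugacy, since $\O_2$ already has infinitely many non-conjugate diagonals with Cantor spectrum (\cite{ES-dad}). The situation resembles that of the triangulations of a manifold, where the useful question is whether two of them have a common subdivision. We answer the corresponding question for groupoids.

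By a \emph{model} we mean a principal, second-countable, Hausdorff, ample groupoid $\G$ such that $C^*_r(\G)$ is a unital Kirchberg algebra. This algebra satisfies the UCT (\cite{Tu}), and $C(\G^{(0)})$ is a C$^*$-diagonal in it with Cantor spectrum. A \emph{morphism} $\G\to\H$ is a map between compact open bisections that preserves products, intersections and disjoint unions. It induces a $^*$-homomorphism $C^*_r(\G)\to C^*_r(\H)$ preserving diagonals, normalisers and conditional expectations. A \emph{refinement} of a model $\G$ is a unital morphism from $\G$ to another model that induces an isomorphism on $K$-theory. By the Kirchberg--Phillips theorem, a refinement is therefore an embedding of a diagonal pair into another diagonal pair in the same C$^*$-algebra.

The invariant comes from the spectrum $\KK(\G)$, in the sense of stable homotopy theory, that Li attached to an ample groupoid in \cite{Li25}. We write $\LL(\G)$ for the Bousfield localisation of $\KK(\G)$ at complex $K$-theory $KU$. The unit space gives a base point $u_\G\in\pi_0\LL(\G)$, and maps preserving base points are called \emph{pointed}.

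\begin{mthm}\label{Thm:classification}
Two models $\G$ and $\H$ have a common refinement if and only if there is a pointed equivalence $\LL(\G)\to\LL(\H)$.
\end{mthm}

Even the transitivity of having a common refinement is not evident from the definition. The invariant is close to being algebraic: Bousfield classified $K$-local spectra by their real, complex and self-conjugate $K$-homology, with Adams operations, together with one $k$-invariant (\cite{Bou85,Bou90}). The next theorem identifies the complex $K$-homology of $\LL(\G)$ and gives the range of the invariant. We call a $K$-local spectrum \emph{admissible} if its homotopy groups are countable and are torsion in negative degrees. We write $\bK(A)$ for the topological $K$-theory spectrum of $A$.

\begin{mthm}\label{Thm:range}
The invariants of models are, up to pointed equivalence, exactly the pairs $(X,u)$ with $X$ admissible and $u\in\pi_0X$. For every model $\G$ there is a natural equivalence of $KU$-modules
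\[
KU\wedge\LL(\G)\simeq\bK(C^*_r(\G))
\]
taking $u_\G$ to the class of the unit. Every unital UCT Kirchberg algebra has a model, and hence a C$^*$-diagonal with Cantor spectrum.
\end{mthm}

A model thus equips the $K$-theory of its C$^*$-algebra with Adams operations. As in the classification of C$^*$-algebras, the theorem for objects is deduced from one for maps. This also decides which $^*$-homomorphisms can be made dynamical.

\begin{mthm}\label{Thm:maps}
Let $\G$ and $\H$ be models.
\begin{enumerate}[(i)]
\item For every pointed map $f:\LL(\G)\to\LL(\H)$ there are a refinement $\iota:\H\to\H'$ and a unital morphism $\varphi:\G\to\H'$ with $\LL(\varphi)\simeq\LL(\iota)\circ f$.
\item Let $\Phi:C^*_r(\G)\to C^*_r(\H)$ be a unital $^*$-homomorphism. There are a refinement $\iota:\H\to\H'$ and a unital morphism $\varphi:\G\to\H'$ such that $\iota_*\circ\Phi$ and $\varphi_*$ are asymptotically unitarily equivalent if and only if $\bK(\Phi)\simeq KU\wedge f$, as $KU$-module maps, for some pointed map $f:\LL(\G)\to\LL(\H)$.
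\end{enumerate}
\end{mthm}

The classification is explicit enough to count models.

\begin{mcor}\label{Cor:examples}
Let $p$ be an odd prime.
\begin{enumerate}[(i)]
\item If $A$ is $\O_2$, $\O_\infty$ or $\O_{p+1}$, then any two models of $A$ have a common refinement.
\item The algebra $M_p(\O_{p+1})$ has exactly $p-1$ models up to common refinement.
\item If $K_0(A)$ and $K_1(A)$ are rational vector spaces, then two models $\G,\H$ of $A$ have a common refinement if and only if $H_n(\G)\otimes\Q\cong H_n(\H)\otimes\Q$ for all $n$.
\end{enumerate}
\end{mcor}

These results do not classify diagonals up to conjugacy. They also leave open the case of twisted groupoids, and that of unit spaces of positive dimension such as those in \cite{ES-all}.

The main step in the proofs is Theorem~\ref{thm:realisation}, which says that every map from $\KK(\G)$ to a connective spectrum with countable homotopy groups is induced by an embedding of $\G$ into an amenable principal groupoid. It is in the spirit of Thomason's theorem that symmetric monoidal categories model all connective spectra (\cite{Tho}). We prove it by attaching cells to groupoids. By the group completion theorem and the Kan--Thurston theorem, a homotopy class of $\KK(\G)$ is carried by a homomorphism from a discrete group to a topological full group. The difficulty is that this discrete group is not principal, and usually not amenable, and it has to be made both without changing its homology.

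For this we extend the \emph{liberation} technique of Sibbel--Winter and Evington--Sibbel (\cite{SW,ES-Cuntz,ES-all}; see also \cite{BCSS}), which removes isotropy by coupling a groupoid to a free action of $\Z$. In \cite{ES-all} the action takes place on a connected space with the $K$-theory of a point. We use instead ample groupoids with the homology of a point, acted on by groups built from actions on trees. These are dynamical relatives of the amenable actions on $\O_\infty$ of Ozawa and Suzuki (\cite{OS}). Their construction uses invariant bases of clopen sets, as in \cite{CEL,LM}.

Several other ingredients have precedents. Excision and continuity for Li's spectra are studied by Corti\~nas and Li (\cite{CL}). Miller proved that homology equivalences induce isomorphisms in $K$-theory (\cite{Mil}), and we rederive the case we need from the spectral sequence of Proietti and Yamashita (\cite{PY}). The Kan--Thurston theorem is used in \cite{KTtw} to produce effective purely infinite minimal ample groupoids from spaces. Section~\ref{sec:minimal} is a groupoid form of a construction of Kumjian (\cite{Kum04}).

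\subsection*{Structure of paper}
Section~\ref{sec:prelim} fixes conventions, and Section~\ref{sec:spectrum} recalls Li's spectrum. Mapping cones of morphisms are built in Section~\ref{sec:cones}. Section~\ref{sec:liberation} contains the liberation of groups, and Section~\ref{sec:minimal} makes groupoids purely infinite and minimal. In Section~\ref{sec:cells} we attach cells and compute $K$-theory. The main results are proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groupoids and morphisms}

From now on, groupoids are second-countable, Hausdorff and ample. The empty groupoid is allowed. We write $\pt$ for the one-point groupoid and $\R_I$ for the full equivalence relation on a countable discrete set $I$. A countable group is regarded as a groupoid with one unit. Let $\Bis(\G)$ be the set of compact open bisections of $\G$. For compact open $U,V\subseteq\G^{(0)}$, we write $U\precsim V$ if some element of $\Bis(\G)$ has source $U$ and range contained in $V$.

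Let $\PA$ be the class of principal amenable groupoids. Recall that $\G$ is amenable if and only if $C^*_r(\G)$ is nuclear. The class $\PA$ is closed under finite products, countable disjoint unions and open subgroupoids. If the restrictions of $\G$ to an open invariant set and to its complement lie in $\PA$, then so does $\G$, and the three C$^*$-algebras form a short exact sequence (see \cite{ADR,BO}).

\begin{dfn}
A \emph{morphism} $\varphi:\G\to\H$ is a map $\Bis(\G)\to\Bis(\H)$ that preserves the empty set, products, intersections and those disjoint unions that are bisections. It is \emph{unital} if both unit spaces are compact and $\varphi(\G^{(0)})=\H^{(0)}$.
\end{dfn}

By non-commutative Stone duality (see \cite{LL}), a morphism amounts to an open subgroupoid $\K\subseteq\H$ together with a proper continuous homomorphism $\pi:\K\to\G$ that is bijective on source fibres. The two descriptions are related by $\varphi(U)=\pi^{-1}(U)$. The formula $\varphi_*(1_U)=1_{\varphi(U)}$ defines a $^*$-homomorphism $C^*_r(\G)\to C^*_r(\H)$, which is injective when $\varphi$ is. These are the maps used in \cite{BL,Li20}. The inclusion of an open subgroupoid is a morphism, and a morphism $\pt\to\G$ is a compact open subset of $\G^{(0)}$.

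A sequence of injective morphisms $\G_1\to\G_2\to\cdots$ has a \emph{limit} $\G_\infty$, obtained by applying Stone duality to $\bigcup_n\Bis(\G_n)$, and $C^*_r(\G_\infty)=\varinjlim C^*_r(\G_n)$. The class $\PA$ is closed under limits. Indeed, nuclearity passes to inductive limits. So does principality, because it says that every compact open bisection disjoint from the unit space is a finite union of compact open bisections $U$ with $U^2=\emptyset$.

\subsection{Homology}

The homology $H_*(\G)$ is that of the complex $C_c(\G^{(\bullet)},\Z)$ of the nerve (\cite{CM,Mat12}). A morphism induces a chain map, by pulling back along $\pi$ and extending by zero. We call it a \emph{homology equivalence} if it induces an isomorphism on homology. We use the following standard facts (see \cite{CM,Mat12,Mat16}).
\begin{enumerate}[(H1)]
\item If an open set $U\subseteq\G^{(0)}$ meets every orbit, then $\G|_U\to\G$ is a homology equivalence.
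\item An open invariant set gives a short exact sequence of chain complexes.
\item Products of groupoids satisfy a natural K\"unneth formula.
\item Homology commutes with limits and takes disjoint unions to direct sums.
\item If a countable group $\Gamma$ acts on $\G$ by automorphisms, there is a spectral sequence $H_p(\Gamma;H_q(\G))\Rightarrow H_{p+q}(\G\rtimes\Gamma)$. It comes from the double complex $C_c(\Gamma^p\times\G^{(q)},\Z)$, so it is natural for equivariant morphisms.
\end{enumerate}

For $\G\in\PA$, Tu's theorem (\cite{Tu}) and \cite[Theorem~A]{PY} give a convergent spectral sequence $H_p(\G;K_q(\mathbb C))\Rightarrow K_{p+q}(C^*_r(\G))$. We need only the following consequence.

\begin{thm}[Proietti--Yamashita]\label{thm:PY}
If $\G\in\PA$ and $H_*(\G)=0$, then $K_*(C^*_r(\G))=0$.
\end{thm}

\subsection{Spectra}\label{subsec:spectra}

We write $\S$ for the sphere spectrum. A map of connective spectra is an equivalence if it is an isomorphism on integral homology. We call a connective spectrum \emph{countable} if its homotopy groups are countable. Equivalently, its homology groups are countable, or it is a CW spectrum with countably many cells, all of non-negative dimension.

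Let $L$ denote localisation at $KU$. By \cite[Section~4]{Bou79}, we have $LX\simeq X\wedge L\S$, the homotopy groups of $L\S$ are countable, and $X\to LX$ is a rational equivalence. So $LX$ is admissible whenever $X$ is connective and countable. Conversely, if $X$ is admissible, then
\begin{equation}\label{eq:cover}
\tau_{\geq0}X\longrightarrow X\quad\text{is a $KU$-equivalence.}
\end{equation}
To see this, note that the cofibre is a colimit of finite extensions of Eilenberg--MacLane spectra of torsion groups, and that these are $KU$-acyclic.

Topological $K$-theory is a functor $\bK$ from C$^*$-algebras to $KU$-modules. It takes short exact sequences to cofibre sequences. It receives a natural map from the algebraic $K$-theory spectrum of the category of projections and partial isometries in matrix algebras over $A$. If $A$ and $B$ are separable and $A$ satisfies the UCT, then $KK(A,B)$ is the group of homotopy classes of $KU$-module maps $\bK(A)\to\bK(B)$. See \cite{LN,Bun}.

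\section{The spectrum of a groupoid}\label{sec:spectrum}

We recall Li's category $\B(\G)$ from \cite{Li25}. Its objects are finite lists $a=(U_1,\dots,U_k)$ of compact open subsets of $\G^{(0)}$, and we write $|a|=\bigsqcup_iU_i$. An arrow $a\to b$ consists of a homeomorphism $h:|a|\to|b|$ and a continuous map $g:|a|\to\G$ such that $g(x)$ has source $x$ and range $h(x)$. Equivalently, it is an invertible matrix of compact open bisections. Concatenation of lists makes $\B(\G)$ a permutative category, and $\KK(\G)$ is its connective $K$-theory spectrum (\cite{Seg}). A morphism of groupoids induces a strict permutative functor, so $\KK$ is a functor. For a group $\Gamma$, the canonical map $\Sigma^\infty B\Gamma_+\to\KK(\Gamma)$ is an equivalence by the Barratt--Priddy--Quillen theorem (\cite{Seg}).

The following is \cite[Theorem~A]{Li25}. We include a proof because we need naturality for our morphisms.

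\begin{prop}[Li]\label{prop:Li}
There is an isomorphism $H_*(\KK(\G))\cong H_*(\G)$, natural in $\G$.
\end{prop}

\begin{proof}
Let $\Sec(a)$ be the set of continuous maps $\sigma:|a|\to\G$ with $s(\sigma(x))=x$. An arrow $(h,g)$ takes $\sigma$ to the map $h(x)\mapsto\sigma(x)g(x)^{-1}$. Let $\B_n$ be the permutative category of objects $a$ equipped with $\sigma_0,\dots,\sigma_n\in\Sec(a)$, with the arrows that preserve these. This is a simplicial permutative category, functorial in $\G$. Since $\Sec(a)$ is non-empty, the simplicial set $\Sec(a)^{\bullet+1}$ is contractible. The realisation of $\B_\bullet$ is therefore equivalent to $\B(\G)$. Group completion commutes with realisation, so $\KK(\G)$ is the realisation of the $K$-theory spectra of the $\B_n$.

An object of $\B_n$ gives a local homeomorphism $(\sigma_0\sigma_1^{-1},\dots,\sigma_{n-1}\sigma_n^{-1}):|a|\to\G^{(n)}$, read as $r\circ\sigma_0$ when $n=0$. This defines an equivalence from $\B_n$ to the category of compact Hausdorff \'etale spaces over $\G^{(n)}$ and their isomorphisms. It is fully faithful because a homeomorphism $h$ over $\G^{(n)}$ comes from exactly one arrow, given by $g(x)=\sigma_0'(h(x))^{-1}\sigma_0(x)$. It is essentially surjective because such a space can be cut into clopen pieces that map injectively to $\G^{(0)}$.

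The latter category is a filtered colimit, over finite families of disjoint compact open subsets of $\G^{(n)}$, of finite powers of the category of finite sets and bijections. So the $K$-theory of $\B_n$ is a filtered colimit of finite wedges of copies of $\S$. Its homology is $C_c(\G^{(n)},\Z)$, concentrated in degree zero. Face maps act by pushing forward, and morphisms of groupoids act by the chain maps above. The spectral sequence of the realisation collapses and gives the result.
\end{proof}

In particular, $\KK(\G)$ is countable, $\pi_0\KK(\G)=H_0(\G)$, and $\varphi$ is a homology equivalence if and only if $\KK(\varphi)$ is an equivalence. By (H4), the functor $\KK$ takes limits to homotopy colimits and disjoint unions to wedges.

Sending $(U_1,\dots,U_k)$ to the projection $1_{U_1}\oplus\dots\oplus1_{U_k}$, and arrows to partial isometries, gives a natural map $\KK(\G)\to\bK(C^*_r(\G))$. We write
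\begin{equation}
\mu_\G:KU\wedge\KK(\G)\longrightarrow\bK(C^*_r(\G))
\end{equation}
for its $KU$-linear extension.

\section{Mapping cones}\label{sec:cones}

\subsection{Gluing along a discrete orbit}\label{subsec:gluing}

Let $\T\in\PA$ have an orbit $N$ consisting of isolated points. Then $\T=\R_N\sqcup\T'$ with $\R_N$ open and discrete, and with $\T'$ closed. Given a morphism $\varphi:\H\to\G$ in $\PA$, with associated map $\pi:\K\to\H$, set
\begin{equation}
P(\varphi,\T)=(\G\times\R_N)\sqcup(\H\times\T').
\end{equation}
As a basis for its topology we take the compact open bisections of $\G\times\R_N$ together with the sets
\begin{equation}
\langle U,V\rangle=\bigl(\varphi(U)\times(V\cap\R_N)\bigr)\cup\bigl(U\times(V\cap\T')\bigr),\quad U\in\Bis(\H),\ V\in\Bis(\T).
\end{equation}

\begin{lem}\label{lem:gluing}
The groupoid $P(\varphi,\T)$ belongs to $\PA$, and $U\times V\mapsto\langle U,V\rangle$ defines a morphism $\H\times\T\to P(\varphi,\T)$. Both $\KK$ and $\bK\circ C^*_r$ take the square
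\[
\begin{tikzcd}
\H\times\R_N\arrow[r]\arrow[d,"\varphi\times\id"']&\H\times\T\arrow[d]\\
\G\times\R_N\arrow[r]&P(\varphi,\T)
\end{tikzcd}
\]
to a homotopy pushout.
\end{lem}

\begin{proof}
The basic sets are bisections. Their collection is closed under inverses, products and intersections, because $\varphi$ preserves these operations and $N$ is invariant. The set $\langle U,V\rangle$ is compact, as it is the continuous image of $(\varphi(U)\times V)\sqcup(U\times(V\cap\T'))$ under the map given by $\pi\times\id$ on $\varphi(U)\times(V\cap\T')$ and by the identity elsewhere. The projection to $\T$ is continuous. Two points with the same image in $\T$ are separated by disjoint bisections of $\G$, or of $\H$. So $P(\varphi,\T)$ is a Hausdorff ample groupoid. It has open part $\G\times\R_N$ and closed part $\H\times\T'$, so it lies in $\PA$.

The morphism from $\H\times\T$ is given by the open subgroupoid $(\K\times\R_N)\sqcup(\H\times\T')$ and the map $(\pi\times\id)\sqcup\id$. The square extends to a map of short exact sequences, both of chain complexes and of C$^*$-algebras, which is the identity on the terms belonging to $\H\times\T'$. This gives the last statement, using Proposition~\ref{prop:Li} for $\KK$.
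\end{proof}

\subsection{The cone of a morphism}

\begin{lem}\label{lem:zero}
There is $\T\in\PA$ with an isolated unit and with $H_*(\T)=0$.
\end{lem}

\begin{proof}
Let $\rho$ be a homeomorphism of the Cantor set $Y$ without periodic points, and fix $y_0\in Y$. Consider the compact space
\[
Y_1=\{(n,\rho^n(y_0)):n\in\N_0\}\cup(\{\infty\}\times Y)\subseteq(\N_0\cup\{\infty\})\times Y
\]
and its isolated point $o=(0,y_0)$. The map $(n,y)\mapsto(n+1,\rho(y))$ is a homeomorphism of $Y_1$ onto $Y_1\setminus\{o\}$ without periodic points. It generates a free partial action of $\Z$, whose groupoid $\T_1$ lies in $\PA$. In $H_0(\T_1)$ we have $[\{o\}]=[Y_1]-[Y_1\setminus\{o\}]=0$.

Let $\T$ be the union of the powers $\T_1^n$ under the open embeddings $t\mapsto(t,o)$. These embeddings act on homology by the cross product with $[\{o\}]=0$. So $H_*(\T)=0$, and $(o,o,\dots)$ is an isolated unit.
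\end{proof}

Fix such a groupoid $\T$ and an isolated unit $o$, with orbit $N$. The \emph{cone} of a morphism $\varphi:\H\to\G$ in $\PA$ is $\C_\varphi=P(\varphi,\T)$. It receives the injective morphism $\G\to\C_\varphi$ given by $U\mapsto U\times\{o\}$.

\begin{prop}\label{prop:cone}
Both $\KK$ and $\bK\circ C^*_r$ take $\H\to\G\to\C_\varphi$ to a cofibre sequence, compatibly with $\mu$. In particular, a homology equivalence between groupoids in $\PA$ induces an isomorphism on the $K$-theory of their C$^*$-algebras.
\end{prop}

\begin{proof}
By (H3), the homology of $\H\times\T$ vanishes. Both functors therefore vanish on $\H\times\T$, by Proposition~\ref{prop:Li} and Theorem~\ref{thm:PY}. Both take the corner embeddings $\H\to\H\times\R_N$ and $\G\to\G\times\R_N$ to equivalences. Now apply Lemma~\ref{lem:gluing} and the naturality of $\mu$. If $\varphi$ is a homology equivalence, then $H_*(\C_\varphi)=0$, so $K_*(C^*_r(\C_\varphi))=0$ by Theorem~\ref{thm:PY}.
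\end{proof}

\section{Liberating groups}\label{sec:liberation}

\subsection{Based actions}

\begin{dfn}
A compact, metrisable, totally disconnected $\Gamma$-space $Y$ is \emph{based} if there is a $\Gamma$-invariant family of clopen sets $(U_i)_{i\in I}$ such that the functions $1_{U_i}$, together with $1_Y$, form a $\Z$-basis of $C(Y,\Z)$. We write $\BA$ for the class of countable torsion-free groups that act amenably on some based space.
\end{dfn}

A countable product of based spaces is based. As a basis, take the finite products of basis functions in distinct coordinates. The same basis shows that if $\Delta\leq\Gamma$ and $Y$ is a based $\Delta$-space, then the coinduced $\Gamma$-space
\[
\{\xi:\Gamma\to Y:\xi(\delta\gamma)=\delta\xi(\gamma)\text{ for }\delta\in\Delta,\ \gamma\in\Gamma\}\cong Y^{\Delta\backslash\Gamma}
\]
is based. Evaluation at $1$ maps it $\Delta$-equivariantly to $Y$.

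\begin{lem}\label{lem:BA}
The class $\BA$ contains the trivial group. It is closed under subgroups, finite products, increasing unions, amalgamated free products and HNN extensions. Every group in $\BA$ acts freely and amenably on some based space.
\end{lem}

\begin{proof}
Subgroups and finite products are immediate. Given countably many subgroups of $\Gamma$ that lie in $\BA$, the product of the corresponding coinduced spaces is a based $\Gamma$-space on which each of these subgroups, and so each of their conjugates, acts amenably. This deals with increasing unions.

Let $\Gamma$ be an amalgam or an HNN extension of groups in $\BA$. Then $\Gamma$ is torsion-free, and it acts on its Bass--Serre tree $T$ preserving an orientation. By the previous paragraph, there is a based $\Gamma$-space $Y$ on which all vertex stabilisers act amenably. Let $\overline T$ be the set of vertices and ends of $T$, with the compact topology generated by the half-trees. Uniform measures on long initial segments of geodesics give approximately equivariant Borel maps from $\overline T$ to the probability measures on the vertices (see \cite[Section~5.2]{BO}). Hence $\Gamma$ acts amenably on $\overline T\times Y$, by \cite[Proposition~11]{Oza}.

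It remains to see that $\overline T$ is based. A continuous integer-valued function on $\overline T$ jumps across only finitely many edges, and it is determined by its jumps up to a constant. The half-tree to which an oriented edge points jumps across that edge only. So these half-trees and the constant function $1$ form a basis.

For freeness, cut a circle along the orbit $\Z\vartheta$ of an irrational rotation. This gives a free action of $\Z$ on a Cantor set. The arc from $n\vartheta$ to $(n+1)\vartheta$ has jumps $\delta_n-\delta_{n+1}$, and these elements form a basis of the finitely supported functions on $\Z$ with sum zero. So this action is based. Given $\Gamma\in\BA$, coinduce it from $\langle\gamma\rangle$ for each $\gamma\neq1$, and take the product of all these spaces with an amenable based $\Gamma$-space.
\end{proof}

The class $\BA$ is large enough for the Kan--Thurston theorem (\cite{KT}).

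\begin{lem}\label{lem:KT}
\begin{enumerate}[(i)]
\item Every group in $\BA$ embeds into an acyclic group in $\BA$.
\item For every finite connected simplicial complex $M$, there are $\Gamma\in\BA$ and a map $B\Gamma\to M$ inducing an isomorphism on integral homology.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Given $\Gamma$, form two successive HNN extensions of $\Gamma\times\Gamma$, whose stable letters conjugate $(\gamma,1)$ to $(\gamma,\gamma)$ and to $(1,\gamma)$ respectively. Call the result $m(\Gamma)$, and embed $\Gamma$ in it as $\Gamma\times1$. The union of the groups $m^n(\Gamma)$ is mitotic, and hence acyclic, by \cite{BDH}. It lies in $\BA$ by Lemma~\ref{lem:BA}.

(ii) We follow Maunder's construction (\cite{Mau}). It starts from the $1$-skeleton of $M$, whose fundamental group is free and so lies in $\BA$. It then adds the remaining simplices one at a time. Let $\Gamma$ be the group constructed so far, and let $\Delta\leq\Gamma$ be the group already attached to the boundary of the next simplex. The new group is $\Gamma*_\Delta\Lambda$, where $\Lambda$ can be any acyclic group containing $\Delta$. By (i) and Lemma~\ref{lem:BA}, every step can be carried out within $\BA$.
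\end{proof}

\subsection{Actions on groupoids with the homology of a point}

\begin{prop}\label{prop:liberation}
Let $\Lambda\in\BA$. There are an action of $\Lambda$ on a groupoid $\W$ and a $\Lambda$-invariant compact open set $E\subseteq\W^{(0)}$ such that
\begin{enumerate}[(i)]
\item the morphism $\pt\to\W$ given by $E$ is a homology equivalence;
\item $\W\rtimes\Lambda\in\PA$.
\end{enumerate}
Consequently, for every subgroup $\Gamma\leq\Lambda$, we have $\W\rtimes\Gamma\in\PA$, and the morphism $j_\Gamma:\Gamma\to\W\rtimes\Gamma$ given by $\{\gamma\}\mapsto E\times\{\gamma\}$ is a homology equivalence.
\end{prop}

\begin{proof}
Let $Y$ be a free amenable based $\Lambda$-space, with family $(U_i)_{i\in I}$, and put $I_+=I\sqcup\{*\}$. Regard $I$ and $Y$ as groupoids consisting only of units. Let $\W_1$ be the cone of the morphism
\[
I\longrightarrow Y\times\R_{I_+},\qquad\{i\}\longmapsto U_i\times\{(i,i)\}.
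\]
This morphism is equivariant, so $\Lambda$ acts on $\W_1$. On homology it is the injection $\Z[I]\to C(Y,\Z)$, whose cokernel is freely generated by $1_Y$. Identify $Y$ with the invariant compact open set $Y\times\{*\}\times\{o\}\subseteq\W_1^{(0)}$. By Proposition~\ref{prop:cone}, the morphism $\pt\to\W_1$ given by $Y$ is a homology equivalence.

Let $\W$ be the limit of the powers $\W_1^n$ under the equivariant morphisms $U\mapsto U\times Y$, and let $E$ be the image of $Y\subseteq\W_1$. Then (i) follows from (H3) and (H4).

The connecting morphism $\W_1^n\to\W_1^{n+1}$ factors through $\W_1^n\times Y$. So $\W\rtimes\Lambda$ is the limit of the groupoids $(\W_1^n\times Y)\rtimes\Lambda$. These are principal because $\W_1^n$ is principal and the action on $Y$ is free. Their C$^*$-algebras $(C^*_r(\W_1^n)\otimes C(Y))\rtimes_r\Lambda$ are nuclear because the action on $Y$ is amenable (see \cite[Section~4.3]{BO}). This proves (ii).

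Finally, $\W\rtimes\Gamma$ is an open subgroupoid of $\W\rtimes\Lambda$, and $j_\Gamma$ is a homology equivalence by (i) and (H5).
\end{proof}

\section{Minimality and pure infiniteness}\label{sec:minimal}

We call $\G$ \emph{purely infinite minimal} if it has more than one unit and $U\precsim V$ for all compact open $U,V\subseteq\G^{(0)}$ with $V\neq\emptyset$. The first lemma is the usual argument of Cuntz.

\begin{lem}\label{lem:Cuntz}
Let $\G\in\PA$ be purely infinite minimal.
\begin{enumerate}[(i)]
\item Every element of $H_0(\G)$ is the class of a non-empty compact open set. Two such sets with the same class are the source and range of a compact open bisection.
\item If $V\subseteq\G^{(0)}$ is compact, open and non-empty, then $\G|_V$ is a model and $\G|_V\to\G$ is a homology equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
The unit space has no isolated points. Hence every object of $\B(\G)$ is isomorphic to a proper compact open subset of any given non-empty compact open set. For non-empty objects $a$ and $b$, there is therefore a non-empty $c$ with $a\oplus c\cong b$. So the isomorphism classes of non-empty objects form a group, and this group is $\pi_0\KK(\G)=H_0(\G)$. This proves (i).

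The groupoid $\G|_V$ is amenable, principal, minimal and locally contracting. Its C$^*$-algebra is thus a unital Kirchberg algebra (\cite{AD}). The last claim is (H1).
\end{proof}

\begin{lem}\label{lem:domination}
Let $\G\in\PA$, and let $D\subseteq\G^{(0)}$ be compact, open and non-empty. There is an injective homology equivalence $\varphi:\G\to\G'$, with $\G'\in\PA$ and $\G'^{(0)}$ infinite, such that $\varphi(D)\precsim\varphi(U)$ for every non-empty compact open $U\subseteq\G^{(0)}$.
\end{lem}

\begin{proof}
\emph{Step 1.} Choose a countable dense invariant set $O\subseteq\G^{(0)}$. Let $\G$ act on $\Omega=O\times\N$ through the first coordinate, and fix $\omega_0\in\Omega$. For $U\in\Bis(\G)$ put
\[
\widetilde U=U\cup\{(g\omega,\omega):g\in U,\ \omega\in\Omega,\ g\omega\text{ is defined}\}\subseteq\G\sqcup\R_\Omega.
\]
The map $U\mapsto\widetilde U$ preserves products and disjoint unions. It preserves intersections because $\G$ is principal. Give $\T_\G=\G\sqcup\R_\Omega$ the topology whose basic sets are the singletons of $\R_\Omega$ and the sets $\widetilde U\setminus F$, with $F\subseteq\R_\Omega$ finite. Each $\widetilde U$ is compact. So $\T_\G$ is a groupoid in $\PA$ with discrete orbit $\Omega$ and closed part $\G$, and $U\mapsto\widetilde U$ is a morphism $\G\to\T_\G$.

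Let $\F\in\PA$ have a distinguished compact open set $D_\F$, viewed as a morphism $\pt\to\F$. Using Subsection~\ref{subsec:gluing}, put
\[
\G\star\F=P(\pt\to\F,\T_\G)=(\F\times\R_\Omega)\sqcup\G.
\]
There are injective morphisms $\lambda:\G\to\G\star\F$ and $\theta:\F\to\G\star\F$ given by
\[
\lambda(U)=U\cup\bigl(D_\F\times(\widetilde U\cap\R_\Omega)\bigr),\qquad\theta(V)=V\times\{(\omega_0,\omega_0)\}.
\]
Since $\lambda$ splits the short exact sequence in (H2), we have
\begin{equation}\label{eq:split}
H_*(\G\star\F)=\lambda_*H_*(\G)\oplus\theta_*H_*(\F),
\end{equation}
with $\lambda_*$ and $\theta_*$ injective. An injective morphism $\psi:\F\to\F'$ with $\psi(D_\F)=D_{\F'}$ induces an injective morphism $\id\star\psi:\G\star\F\to\G\star\F'$. It is $\psi\times\id$ on the open part and the identity on $\G$, and it commutes with $\lambda$ and $\theta$.

\emph{Step 2.} Put $\F_0=\G$, with distinguished set $D$. Inductively put $\F_{n+1}=\G\star\F_n$, with distinguished set $\lambda(D)$. Define $\psi_n:\F_n\to\F_{n+1}$ by $\psi_0=\lambda$ and $\psi_{n+1}=\id\star\psi_n$. These morphisms preserve the distinguished sets. Their limit $\F\in\PA$ carries injective morphisms $\lambda:\G\to\F$ and $\theta:\F\to\F$. By \eqref{eq:split} and (H4), the group $H_*(\F)$ is the direct sum of the copies $\theta_*^k\lambda_*H_*(\G)$ of $H_*(\G)$, for $k\geq0$.

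Let $\F_\infty\in\PA$ be the limit of $\F\xrightarrow{\theta}\F\xrightarrow{\theta}\cdots$. Then $\theta$ becomes an automorphism of $\F_\infty$, and
\begin{equation}\label{eq:induced}
H_*(\F_\infty)=\bigoplus_{k\in\Z}\theta_*^k\lambda_*H_*(\G).
\end{equation}
If $U\subseteq\G^{(0)}$ is compact, open and non-empty, then some $\omega\in\Omega$ lies over $U$. In $\F_1$, the set $\lambda(U)$ contains $D\times\{\omega\}$, which is equivalent to $D\times\{\omega_0\}=\theta(D)$. Hence $\theta(\lambda(D))\precsim\lambda(U)$ in $\F_\infty$.

\emph{Step 3.} Let $(\W,E)$ be given by Proposition~\ref{prop:liberation} for the group $\Z$. Put
\[
\G'=(\F_\infty\times\W)\rtimes\Z,\qquad\varphi(U)=\lambda(U)\times E,
\]
where $\Z$ acts on $\F_\infty$ by $\theta$. The groupoid $\G'$ is amenable, and its unit space is infinite. An isotropy element of $\G'$ projects to one of $\W\rtimes\Z$, so its $\Z$-coordinate vanishes. It then lies in the principal groupoid $\F_\infty\times\W$, and so is a unit. Thus $\G'\in\PA$.

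By (H3) and \eqref{eq:induced}, the $\Z$-module $H_*(\F_\infty\times\W)$ is induced from $H_*(\G)$. So $\varphi$ is a homology equivalence by (H5). Finally, the generator of $\Z$ carries $\varphi(D)$ to $\theta(\lambda(D))\times E$, and $\theta(\lambda(D))\times E\precsim\varphi(U)$ by Step 2.
\end{proof}

\begin{prop}\label{prop:minimal}
Every $\G\in\PA$ admits an injective homology equivalence into a purely infinite minimal groupoid in $\PA$.
\end{prop}

\begin{proof}
If $\G$ is empty, first replace it by the groupoid of Lemma~\ref{lem:zero}. Apply Lemma~\ref{lem:domination} repeatedly to obtain $\G=\G_0\to\G_1\to\cdots$, using sets $D_n\subseteq\G_n^{(0)}$. Each unit space is $\sigma$-compact. We can therefore choose the $D_n$ so that, for each $k$ and each compact open $U\subseteq\G_k^{(0)}$, the image of $U$ lies in $D_n$ for all large $n$. Any two compact open subsets of the unit space of the limit come from a common stage. So the limit is purely infinite minimal, and $\G$ maps to it by a homology equivalence by (H4).
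\end{proof}

\section{Attaching cells}\label{sec:cells}

\subsection{The realisation theorem}

\begin{lem}\label{lem:kill}
Let $\G\in\PA$, let $f:\KK(\G)\to X$ be a map of spectra, and let $\alpha\in\pi_n\KK(\G)$ satisfy $f_*(\alpha)=0$. There is an injective morphism $\varphi:\G\to\G'$, with $\G'\in\PA$, such that $\varphi_*(\alpha)=0$ and $f$ factors up to homotopy through $\KK(\varphi)$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:minimal}, we may assume that $\G$ is purely infinite minimal. If $n=0$, then $\alpha$ is represented by a morphism $\pt\to\G$, by Lemma~\ref{lem:Cuntz}, and we take its cone. So let $n\geq1$.

\emph{Step 1: carrying $\alpha$ by a group.} Choose a non-empty compact open set $V$ with $[V]=0$ in $H_0(\G)$. The objects $V^{\oplus k}$ are cofinal in $\B(\G)$, and each of them is isomorphic to $V$. Put $\Aut_\infty=\bigcup_k\Aut(V^{\oplus k})$. By the group completion theorem (\cite{RW}, \cite[Section~IV.4]{Wei}), there is an acyclic map $B\Aut_\infty\to\Omega_0^\infty\KK(\G)$. Its restriction to $B\Aut(V^{\oplus k})$ is the canonical map translated by $-k[V]$. As $[V]=0$, this restriction is homotopic to the canonical map.

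Represent $\alpha$ by a map $S^n\to\Omega_0^\infty\KK(\G)$, and let $M_\infty$ be its homotopy pullback along the acyclic map. Then $M_\infty\to S^n$ is acyclic, so $\Sigma^\infty(M_\infty)_+\simeq\Sigma^\infty S^n_+$. Consequently, the induced map $\Sigma^\infty(M_\infty)_+\to\KK(\G)$ has $\alpha$ in its image on $\pi_n$, and its composite with $f$ is null-homotopic.

By compactness, the same two properties hold for some finite connected simplicial complex $M$ mapping to $M_\infty$. The map $M\to B\Aut_\infty$ factors up to homotopy through some $B\Aut(V^{\oplus k})\simeq B\Aut(V)$. Now precompose with the map $B\Gamma\to M$ of Lemma~\ref{lem:KT}(ii), which is a stable equivalence. We obtain $\Gamma\in\BA$ and a homomorphism $\beta:\Gamma\to\Aut(V)$ such that the induced map
\[
b:\KK(\Gamma)\simeq\Sigma^\infty B\Gamma_+\longrightarrow\KK(\G)
\]
has $\alpha$ in its image on $\pi_n$, and $f\circ b$ is null-homotopic. Each $\beta(\gamma)$ is a compact open bisection of $\G$ with source and range $V$.

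\emph{Step 2: liberation.} By Lemma~\ref{lem:KT}(i), we may embed $\Gamma$ into an acyclic group $\Lambda\in\BA$. Let $(\W,E)$ be given by Proposition~\ref{prop:liberation} for $\Lambda$. Consider the commuting diagram of morphisms
\[
\begin{tikzcd}[column sep=large]
\Gamma\arrow[r,"\chi_0"]\arrow[d,"j_\Gamma"']&\G\times\Lambda\arrow[d,"\id\times j_\Lambda"]&\G\arrow[l,"i"']\\
\W\rtimes\Gamma\arrow[r,"\chi"]&\G\times(\W\rtimes\Lambda).
\end{tikzcd}
\]
Here $i(U)=U\times\{1\}$ and $\chi_0(\{\gamma\})=\beta(\gamma)\times\{\gamma\}$. The morphism $\chi$ sends $U\times\{\gamma\}$, for $U\in\Bis(\W)$, to $\beta(\gamma)\times(U\times\{\gamma\})$. It corresponds to the open subgroupoid
\[
\{(g,(w,\gamma)):\gamma\in\Gamma,\ g\in\beta(\gamma),\ w\in\W\}
\]
and its projection onto $\W\rtimes\Gamma$, which is proper and bijective on source fibres.

The two groupoids in the bottom row lie in $\PA$. The vertical morphisms are homology equivalences by Proposition~\ref{prop:liberation} and (H3). So is $i$, since $\Lambda$ is acyclic.

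Forgetting the $\Lambda$-coordinate of arrows gives a permutative functor $\B(\G\times\Lambda)\to\B(\G)$. It is left inverse to the functor induced by $i$, so it induces the inverse of the equivalence $\KK(i)$. Its composite with the functor induced by $\chi_0$ induces $b$. Thus the equivalences in the diagram identify $\KK(\chi)$ with $b$.

Let $\G'=\C_\chi$, and let $\varphi$ be the composite $\G\to\G\times(\W\rtimes\Lambda)\to\C_\chi$. By Proposition~\ref{prop:cone}, the map $\KK(\varphi)$ exhibits $\KK(\G')$ as the cofibre of $b$. So it kills $\alpha$, and $f$ factors through it.
\end{proof}

\begin{thm}\label{thm:realisation}
Let $\G\in\PA$, let $X$ be a countable connective spectrum, and let $f:\KK(\G)\to X$ be a map. There are a purely infinite minimal groupoid $\G'\in\PA$, an injective morphism $\varphi:\G\to\G'$ and an equivalence $f':\KK(\G')\to X$ such that $f'\circ\KK(\varphi)\simeq f$.
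\end{thm}

\begin{proof}
Let $\mathcal S_0=\pt$, and let $\mathcal S_{n+1}$ be the cone of $\mathcal S_n\to\emptyset$. Then $\KK(\mathcal S_n)\simeq\Sigma^n\S$. Let $\G_0$ be the disjoint union of $\G$ with one copy of $\mathcal S_n$ for each $n\geq0$ and each element of $\pi_nX$. Then $f$ extends to a map $f_0:\KK(\G_0)\to X$ that is surjective on homotopy groups.

Using Lemma~\ref{lem:kill}, construct injective morphisms $\G_0\to\G_1\to\cdots$ in $\PA$ and maps $f_k:\KK(\G_k)\to X$, each extending the previous one up to homotopy. All homotopy groups involved are countable. By a diagonal enumeration, we can arrange that every element of the kernel of every $(f_k)_*$ is killed at some later stage.

Let $\G_\infty$ be the limit. The $f_k$ assemble to a map from the homotopy colimit $\KK(\G_\infty)$ to $X$, and this map is bijective on homotopy groups. Finally, apply Proposition~\ref{prop:minimal} to $\G_\infty$.
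\end{proof}

\subsection{The \texorpdfstring{$K$}{K}-theory computation}

\begin{thm}\label{thm:Ktheory}
For every $\G\in\PA$, the map $\mu_\G:KU\wedge\KK(\G)\to\bK(C^*_r(\G))$ is an equivalence.
\end{thm}

\begin{proof}
Call $\G\in\PA$ \emph{good} if $\mu_\G$ is an equivalence. By Proposition~\ref{prop:cone}, the source of a homology equivalence in $\PA$ is good if and only if its target is.

Let $\G,\H\in\PA$, and let $f:\KK(\H)\to\KK(\G)$ be any map. Apply Theorem~\ref{thm:realisation} to $(f,\id):\KK(\H\sqcup\G)\to\KK(\G)$. This gives morphisms $\H\to\G'\leftarrow\G$, of which the second is a homology equivalence and the first induces $f$. Taking $f$ to be an equivalence shows that whether $\G$ is good depends only on $\KK(\G)$. Every countable connective spectrum is of this form, by Theorem~\ref{thm:realisation} applied to the empty groupoid. We may therefore speak of good spectra.

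The sphere $\S=\KK(\pt)$ is good, and countable wedges of good spectra are good. As every map is induced by a morphism, Proposition~\ref{prop:cone} shows that the cofibre of a map between good spectra is good. By induction, the skeleta of a countable connective CW spectrum are good. The spectrum itself is the cofibre of a self-map of the wedge of its skeleta, so it is good too.
\end{proof}

\section{Classification of groupoid models}\label{sec:main}

Recall that $\LL(\G)=L\KK(\G)$, with base point $u_\G$ the image of $[\G^{(0)}]\in\pi_0\KK(\G)$. By Theorem~\ref{thm:Ktheory}, a unital morphism $\varphi$ between models is a refinement if and only if $\LL(\varphi)$ is an equivalence. We now restate and prove the results of the introduction.

\begin{thm}[Theorem~\ref{Thm:maps}]
Let $\G$ and $\H$ be models.
\begin{enumerate}[(i)]
\item For every pointed map $f:\LL(\G)\to\LL(\H)$ there are a refinement $\iota:\H\to\H'$ and a unital morphism $\varphi:\G\to\H'$ with $\LL(\varphi)\simeq\LL(\iota)\circ f$.
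\item Let $\Phi:C^*_r(\G)\to C^*_r(\H)$ be a unital $^*$-homomorphism. There are a refinement $\iota$ of $\H$ and a unital morphism $\varphi$ such that $\iota_*\circ\Phi$ and $\varphi_*$ are asymptotically unitarily equivalent if and only if $\bK(\Phi)\simeq KU\wedge f$ for some pointed map $f$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Put $X=\tau_{\geq0}\LL(\H)$, a countable connective spectrum. As their sources are connective, the maps
\[
\KK(\G)\longrightarrow\LL(\G)\xrightarrow{\ f\ }\LL(\H)\qquad\text{and}\qquad\KK(\H)\longrightarrow\LL(\H)
\]
lift to $X$. Apply Theorem~\ref{thm:realisation} to the resulting map $\KK(\G\sqcup\H)\to X$. We obtain a purely infinite minimal $\G'\in\PA$ with $\KK(\G')\simeq X$, and injective morphisms $\varphi_0:\G\to\G'$ and $\iota_0:\H\to\G'$ inducing the two lifts. By \eqref{eq:cover}, the map $\LL(\iota_0)$ is an equivalence, and $\LL(\varphi_0)\simeq\LL(\iota_0)\circ f$.

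Since $f$ is pointed, the non-empty sets $\varphi_0(\G^{(0)})$ and $V=\iota_0(\H^{(0)})$ have the same class in $H_0(\G')=\pi_0\LL(\H)$. By Lemma~\ref{lem:Cuntz}, they are the source and range of some $W\in\Bis(\G')$, and $\H'=\G'|_V$ is a model with $\KK(\H')\simeq\KK(\G')$. Define unital morphisms into $\H'$ by $\iota(U)=\iota_0(U)$ and $\varphi(U)=W\varphi_0(U)W^{-1}$. Conjugation by $W$ replaces the functor on $\B(\G)$ by a monoidally isomorphic one, so it does not change the homotopy class of the induced map. Hence $\iota$ is a refinement and $\LL(\varphi)\simeq\LL(\iota)\circ f$.

(ii) If $\iota$ and $\varphi$ exist, then $\iota_*\circ\Phi$ and $\varphi_*$ have the same $KK$-class, and we can take $f=\LL(\iota)^{-1}\circ\LL(\varphi)$. Conversely, given $f$, choose $\iota$ and $\varphi$ by (i). Then $\bK(\iota_*\circ\Phi)\simeq\bK(\varphi_*)$ as $KU$-module maps. Since $C^*_r(\G)$ satisfies the UCT, these two unital $^*$-homomorphisms have the same $KK$-class. They are asymptotically unitarily equivalent by \cite[Theorem~4.1.1]{Phi}.
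\end{proof}

\begin{thm}[Theorem~\ref{Thm:classification}]
Two models $\G$ and $\H$ have a common refinement if and only if there is a pointed equivalence $\LL(\G)\to\LL(\H)$.
\end{thm}

\begin{proof}
Refinements induce pointed equivalences, which gives one implication. Conversely, apply Theorem~\ref{Thm:maps}(i) to a pointed equivalence $f$. Then $\LL(\varphi)$ is an equivalence, so both $\varphi$ and $\iota$ are refinements.
\end{proof}

\begin{rem}
The same proof, with $X=\KK(\H)$, classifies models under a finer relation. Two models admit unital homology equivalences into a common model if and only if there is a pointed equivalence $\KK(\G)\to\KK(\H)$.
\end{rem}

\begin{thm}[Theorem~\ref{Thm:range}]
The invariants of models are, up to pointed equivalence, exactly the pairs $(X,u)$ with $X$ admissible and $u\in\pi_0X$. There is a natural equivalence $KU\wedge\LL(\G)\simeq\bK(C^*_r(\G))$ taking $u_\G$ to the class of the unit. Every unital UCT Kirchberg algebra has a model, and hence a C$^*$-diagonal with Cantor spectrum.
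\end{thm}

\begin{proof}
The spectrum $\LL(\G)$ is admissible by Subsection~\ref{subsec:spectra}. Conversely, let $(X,u)$ be given. Theorem~\ref{thm:realisation}, applied to the empty groupoid, gives a purely infinite minimal $\G'\in\PA$ with $\KK(\G')\simeq\tau_{\geq0}X$. By Lemma~\ref{lem:Cuntz}, there is a non-empty compact open set $V$ with class $u$. By \eqref{eq:cover}, the model $\G'|_V$ has invariant $(X,u)$. The second statement is Theorem~\ref{thm:Ktheory}.

Let $A$ be a unital UCT Kirchberg algebra, and let $M_i$ be a Moore spectrum for $K_i(A)$. Put $X=L(M_0\vee\Sigma M_1)$, and let $u$ be the image of $[1_A]_0\in K_0(A)=\pi_0M_0$. The C$^*$-algebra of a model with invariant $(X,u)$ has the same pointed $K$-theory as $A$. It is isomorphic to $A$ by the Kirchberg--Phillips theorem.
\end{proof}

\begin{cor}[Corollary~\ref{Cor:examples}]
Let $p$ be an odd prime.
\begin{enumerate}[(i)]
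\item Any two models of $\O_2$, of $\O_\infty$ or of $\O_{p+1}$ have a common refinement.
\item The algebra $M_p(\O_{p+1})$ has exactly $p-1$ models up to common refinement.
\item If $K_0(A)$ and $K_1(A)$ are rational vector spaces, then two models $\G,\H$ of $A$ have a common refinement if and only if $H_n(\G)\otimes\Q\cong H_n(\H)\otimes\Q$ for all $n$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorems~\ref{Thm:classification} and~\ref{Thm:range}, we must classify the pointed admissible spectra $(X,u)$ with the relevant $K$-homology. For $\O_2$, the spectrum $X$ is $K$-local and $KU$-acyclic, so it is contractible. For $\O_\infty$, the map $u:\S\to X$ is a $KU$-equivalence, so $X\simeq L\S$ as a pointed spectrum.

Suppose that $KU_0(X)=\Z/p$ and $KU_1(X)=0$. Then $X$ is $p$-local and rationally trivial. Let $r$ generate $(\Z/p^2)^\times$. By \cite[Section~4]{Bou79}, the spectrum $X$ is the fibre of $\psi^r-1$ on $KU_{(p)}\wedge X$. So $\pi_{2j}X$ is the subgroup of $KU_{2j}(X)\cong\Z/p$ fixed by $\psi^r$. The operation $\psi^r$ acts on this group as multiplication by $cr^j$, for a unit $c$ independent of $j$. Hence $\pi_{2j}X\neq0$ for exactly one residue class of $j$ modulo $p-1$.

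For such a $j$, any non-zero element of $\pi_{2j}X$ extends to a $KU$-equivalence $\Sigma^{2j}\S/p\to X$. Thus $X$ is determined by the residue class of $j$, and every class occurs. Moreover, $u$ is determined by its image in $KU_0(X)$. For $M_p(\O_{p+1})$ this image is zero, so there are $p-1$ possibilities. For $\O_{p+1}$ it is non-zero, and $u$ extends to a pointed equivalence $L(\S/p)\to X$. This proves (i) and (ii).

In (iii), multiplication by each prime is a $KU$-equivalence of $X=\LL(\G)$, and hence an equivalence. So $X$ is rational, and it is determined by the groups $\pi_nX=H_n(\G)\otimes\Q$. Up to automorphisms of $X$, the base point is determined by whether it vanishes, and it vanishes exactly when $[1_A]_0=0$.
\end{proof}

\end{document}
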